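\documentclass[11pt,letterpaper]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb F}
\newcommand{\hgt}{\mathrm{ht}}

\title{Approximating Spanners: Polynomial and Optimal Lower Bounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Chlamt\'a\v{c}, Dinitz, Kortsarz and Laekhanukit showed that the sparsest additive spanner is as hard to approximate as Label Cover. We prove that it is NP-hard, under randomized reductions, to approximate within a \emph{polynomial} factor, even if the algorithm is allowed polynomially larger stretch than the optimum. Given an undirected unweighted graph that has a $+1$-spanner with $2n$ edges, it is hard to find a $+n^{\delta}$-spanner with $n^{24/23-\eps}$ edges, where $\delta=\delta(\eps)>0$.

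The same construction determines the approximability of multiplicative $k$-spanners in graphs with edge lengths, for every integer $k\ge 21$. Unless $\mathrm{NP}\subseteq\mathrm{P/poly}$, no polynomial-time algorithm improves by a factor of $n^{\eps}$ on the ratio guaranteed by the greedy spanner. We also obtain hardness $n^{1/11-\eps}$ for distance preservers, pairwise spanners and Directed Steiner Forest with uniform costs. The reductions start directly from 3SAT and use no PCP theorem.
\end{abstract}

\section{Introduction}

A \emph{spanner} of a graph is a subgraph with nearly the same distances. Much of the theory of spanners concerns what holds in every graph. The greedy algorithm of Alth\"ofer et al.~\cite{ADDJS93} achieves multiplicative stretch $2t-1$ with $O(n^{1+1/t})$ edges. In unweighted graphs, additive stretch $6$ is possible with $O(n^{4/3})$ edges~\cite{BKMP10}, and the exponent $4/3$ cannot be lowered for any additive stretch $n^{o(1)}$~\cite{AB17}.

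A particular graph may have a much sparser spanner than these theorems promise. The optimization question is whether an efficient algorithm can find it. For additive spanners this question was taken up by Chlamt\'a\v{c}, Dinitz, Kortsarz and Laekhanukit~\cite{CDKL17}, who also studied distance preservers, pairwise spanners and Directed Steiner Forest. For all four problems their upper bounds are polynomial in $n$, while the lower bounds are of the form $2^{\log^{1-\eps}n}$ and come from Label Cover. To obtain polynomial hardness by that route one would need PCPs with constantly many queries and polynomially small error, as predicted by the Sliding Scale Conjecture~\cite{BGLR93}.

In this paper we obtain polynomial hardness without that conjecture. A shortest path can be long, and a long path can read an entire witness.

\subsection{Our Results and Techniques}

Graphs are undirected unless stated otherwise, $n$ is the number of vertices, and $d_G$ is the distance in $G$. A gap problem is \emph{NP-hard under randomized reductions} if a polynomial-time reduction always maps satisfiable 3CNF formulas to YES instances, and maps unsatisfiable ones to NO instances with probability at least $1/2$. A polynomial-time algorithm for such a problem gives $\mathrm{NP}\subseteq\mathrm{coRP}$, and hence $\mathrm{NP}=\mathrm{ZPP}$.

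\begin{definition}
A \emph{$+k$-spanner} of an unweighted graph $G$ is a spanning subgraph $H$ with $d_H(u,v)\le d_G(u,v)+k$ for all $u,v$. \textsc{Additive $k$-Spanner} asks for one with the fewest edges.
\end{definition}

Our main result is the following.

\begin{theorem}\label{thm:additive}
For every $\eps>0$ there is $\delta>0$ such that it is NP-hard under randomized reductions to distinguish these two cases for an unweighted graph $G$.
\begin{itemize}
\item YES: $G$ has a $+1$-spanner with at most $2n$ edges.
\item NO: every $+n^{\delta}$-spanner of $G$ has more than $2n^{24/23-\eps}$ edges.
\end{itemize}
In particular, unless $\mathrm{NP}=\mathrm{ZPP}$, \textsc{Additive $k$-Spanner} has no polynomial-time $n^{1/23-\eps}$-approximation for any $1\le k\le n^\delta$.
\end{theorem}

The bound in~\cite{CDKL17} is $2^{\log^{1-\eps}n}/k^3$. It assumes that NP has no quasi-polynomial time algorithms, and it holds the algorithm to the same stretch as the optimum. As observed there, the algorithm of~\cite{BBMRY13} gives an $\tilde O(\sqrt n)$-approximation. So the best possible ratio is $n^{\Theta(1)}$. The stretch in our YES case cannot be lowered, since the only $+0$-spanner of $G$ is $G$ itself.

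For multiplicative stretch we determine the exponent.

\begin{definition}
In \textsc{$k$-Spanner with Lengths} the input is a connected graph $G$ with positive edge lengths. The goal is a spanning subgraph $H$ with the fewest edges such that $d_H(u,v)\le k\cdot d_G(u,v)$ for all $u,v$.
\end{definition}

Let $\gamma_k(n)$ be the maximum number of edges in an $n$-vertex graph of girth greater than $k+1$. The greedy $k$-spanner has girth greater than $k+1$~\cite{ADDJS93}, so it is a $\gamma_k(n)/(n-1)$-approximation.

\begin{theorem}\label{thm:mult}
Fix an integer $k\ge2$ and $\eps>0$. Unless $\mathrm{NP}\subseteq\mathrm{P/poly}$, \textsc{$k$-Spanner with Lengths} has no polynomial-time approximation with ratio
\[
n^{-\eps}\cdot\min\{\gamma_k(n)/n,\ n^{1/11}\}.
\]
\end{theorem}

The Moore bound gives $\gamma_k(n)=O(n^{1+1/\lceil k/2\rceil})$. Thus for every $k\ge21$ the greedy ratio is optimal up to a factor of $n^\eps$, whatever the true growth of $\gamma_k$ may be. Under the Erd\H{o}s girth conjecture the threshold is $n^{1/\lceil k/2\rceil}$. Non-uniformity is used only to supply a dense graph of large girth.

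Both theorems rest on a hard instance of a pairwise problem. Given a set $P$ of vertex pairs, a \emph{distance preserver} keeps their distances exactly, a \emph{pairwise spanner} keeps each within a prescribed bound, and a \emph{directed Steiner forest} contains a directed path for each. In every case we minimize the number of edges.

\begin{theorem}\label{thm:pairs}
Unless $\mathrm{NP}=\mathrm{ZPP}$, none of these three problems has a polynomial-time $n^{1/11-\eps}$-approximation, for any $\eps>0$. For the first two this holds in undirected unweighted graphs.
\end{theorem}

We do not claim that the exponents $1/23$ and $1/11$ are tight. Our paths have polynomial length, so the method says nothing about Label Cover, or about unweighted multiplicative spanners of constant stretch.

\subsection{Related Work}

Label Cover hardness was proved for Directed Steiner Forest by Dodis and Khanna~\cite{DK99}, and for several spanner problems by Kortsarz~\cite{Kor01} and by Elkin and Peleg~\cite{EP07}. Dinitz, Kortsarz and Raz~\cite{DKR16} obtained $2^{(\log^{1-\eps}n)/k}$ for unweighted multiplicative spanners. For Directed Steiner Forest there are also lower bounds polynomial in the number of pairs, under stronger hypotheses~\cite{DM18,MRS21}. These are not polynomial in $n$. On the algorithmic side, \cite{CDKL17} gives ratio $n^{3/5+\eps}$ for the problems of Theorem~\ref{thm:pairs}, and Abboud and Bodwin~\cite{AB24} improved this to $n^{4/7+\eps}$ for uniform-cost Directed Steiner Forest.

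Hoppenworth, Long, Mahabadi and Tarnawski~\cite{HLMT26} recently used list recovery of codes to prove an unconditional lower bound for \emph{online} Directed Steiner Forest. Polynomial NP-hardness through direct algebraic encodings has also recently been shown for lattice problems, for example in~\cite{HS26}.

We use several known ideas. Our graphs with unique paths come from Behrend's construction~\cite{Beh46}, as developed in~\cite{Hes03,CE06,AB17}. Chuzhoy and Khanna~\cite{CK09} used related labelings to exclude unintended paths in a reduction. Replacing edges by long paths and vertices by gadgets is the obstacle product of~\cite{AB17}. Our pruning of partial solutions resembles Goldreich--Levin decoding~\cite{GL89}. Sampling constraints and taking a union bound over solutions appears in~\cite{DKR16}, as does the use of demand edges of large girth, which goes back to Elkin and Peleg.

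\section{Overview of the Hardness Results}\label{sec:overview}

\paragraph{Intuition for the tests.}
We express satisfiability as choosing one vector per clause so that the vectors sum to zero. A path makes these choices in order and carries two linear hashes of the partial sum. At each step it must use a purchased item for each hash value. An honest solution buys the hash values of one partial sum per step. A dishonest solution of moderate cost can support only a short list of partial sums on many hash functions. Any other partial sum is supported on a small fraction $\eta$ of the hash functions, and so on only an $\eta^2$ fraction of the pairs of hash functions. This lets us discard it and keep the list short until the last step.

\paragraph{Intuition for the graphs.}
We lay many tests along paths that share edges, obtaining a layered graph that we call a \emph{connector}. If the formula is satisfiable, few edges join all its sources to all its sinks. Otherwise nearly one edge per designated pair is needed. For additive spanners we place a connector at each vertex of a second graph with unique paths. A cheap detour around a connector costs a little stretch. A solution that cannot use the connectors pays this many times along a path, while the honest solution pays it only at the two ends.

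\paragraph{Conventions.}
Throughout, $\varphi$ is a 3CNF formula with $m$ clauses, and $d\ge100$ is an integer constant that will depend on $\eps$. We assume that $m$ is sufficiently large in terms of $d$. Let
\[
q=\text{the least power of two that is at least }m^d,\qquad M=q^d .
\]
We write $f\lesssim g$ if $f\le q^Cg$ for an absolute constant $C$ that \emph{does not depend on $d$}. The hidden factors are therefore $M^{O(1/d)}$. ``With high probability'' means with probability $1-o(1)$ as $m\to\infty$. All constructions take time polynomial in $M$, and hence in $m$.

In a layered graph every edge joins consecutive layers. A path is \emph{monotone} if each of its edges advances one layer.

\section{Tests for 3SAT}\label{sec:tests}

Let $A=\F_2^r$, where $2^r=M^2$. Set
\[
\Sigma=A\times A,\qquad X_0=[m^2M],\qquad X=X_0\times X_0,\qquad J=2m^2 .
\]

\begin{definition}
A \emph{test} consists of \emph{addresses} $x_1,\dots,x_J\in X$ and a directed layered graph whose layers are a start vertex, $J$ copies of $\Sigma$, and an end vertex. A \emph{purchase} is a sequence $F=(F_1,\dots,F_J)$ of subsets of $X\times\Sigma$. Its \emph{width} is $\max_j|F_j|$. It \emph{passes} the test if some path from start to end, with inner vertices $\sigma_1,\dots,\sigma_J$, has $(x_j,\sigma_j)\in F_j$ for all $j$.
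\end{definition}

\begin{theorem}\label{thm:tests}
A randomized polynomial-time algorithm turns $\varphi$ into a polynomial-time sampler of tests with the following properties.
\begin{enumerate}
\item If $\varphi$ is satisfiable, some purchase of width $m^4M^4$ passes every test the sampler can produce.
\item If $\varphi$ is unsatisfiable, then with high probability over the construction, every purchase of width at most $M^5/q$ passes a sampled test with probability at most $1/5$.
\end{enumerate}
\end{theorem}

\subsection{A useful lemma from previous work}

\begin{lemma}[Alon et al.~\cite{ADMPT99}]\label{lem:load}
Let $\mathcal K$ be a set of at most $2^r$ vectors in a finite-dimensional space over $\F_2$, and let $h$ be a uniformly random linear map from that space to $\F_2^r$. Then the expectation of $\max_y|\mathcal K\cap h^{-1}(y)|$ is $O(r\log r)$.
\end{lemma}

For each $x\in X$ choose an independent uniformly random linear map $h_x:\F_2^{3m}\to A$. Call $x$ \emph{good} for a set $\mathcal K$ if $h_x$ sends at most $m^2$ elements of $\mathcal K$ to any one value.

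\begin{lemma}\label{lem:hash}
With high probability both of the following hold.
\begin{enumerate}
\item[(a)] For every $\mathcal K\subseteq\F_2^{3m}$ with $|\mathcal K|\le M^2$, all but a $1/(100m)$ fraction of $X$ is good for $\mathcal K$.
\item[(b)] For every $p\neq0$, at most a $2/M^2$ fraction of the $x\in X$ have $h_x(p)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix a nonempty $\mathcal K$. Since $r=O(d^2\log m)$, Lemma~\ref{lem:load} and Markov's inequality show that each $x$ fails to be good with probability at most $1/(200m)$. By the Chernoff bound, (a) fails for $\mathcal K$ with probability at most $\exp(-m^3M^2/600)$. There are at most $2^{3mM^2}$ such sets.

For fixed $p\ne0$, the number of $x$ with $h_x(p)=0$ is binomial with mean $|X|/M^2=m^4$. It exceeds twice its mean with probability at most $\exp(-m^4/3)$. There are fewer than $2^{3m}$ choices of $p$.
\end{proof}

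\subsection{The Reduction}

For each variable, list the clauses containing it, and create one coordinate for every two consecutive clauses on the list. This uses at most $3m$ coordinates. For a clause $i$ and an assignment $a$ to its variables that satisfies it, define $g_{i,a}\in\F_2^{3m}$ as follows. In each coordinate involving clause $i$ it holds the value that $a$ gives to the variable of that coordinate, and elsewhere it is zero. Each clause has at most seven such vectors, and
\begin{equation}\label{eq:sum}
\varphi\text{ is satisfiable}\iff g_{1,a_1}+\dots+g_{m,a_m}=0\text{ for some }a_1,\dots,a_m .
\end{equation}

To sample a test, choose $x,x'\in X$ and \emph{masks} $\mu_1,\dots,\mu_J\in A$ uniformly and independently. Divide the $J$ layers into $m$ \emph{rounds} of $2m$ layers each. A vertex of layer $j$ represents a \emph{state} $(y,y')\in A^2$:
\begin{itemize}
\item In the first $m$ layers of a round, the address is $x$ and the state is represented by $(y,\,y'+\mu_j)$.
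\item In the last $m$ layers of a round, the address is $x'$ and the state is represented by $(y',\,y+\mu_j)$.
\end{itemize}
The start vertex has state $(0,0)$. Edges within a round preserve the state. An edge entering round $i$ adds $(h_x(g_{i,a}),h_{x'}(g_{i,a}))$ to the state, for any satisfying assignment $a$ of clause $i$. In the last layer, only state $(0,0)$ is joined to the end vertex.

Thus every path from start to end arises from some choices $a_1,\dots,a_m$. Writing $p_i=g_{1,a_1}+\dots+g_{i,a_i}$, its state in round $i$ is $(h_x(p_i),h_{x'}(p_i))$, and $h_x(p_m)=h_{x'}(p_m)=0$.

\subsection{Analysis}

\subsubsection{Soundness}

Suppose that $\varphi$ is unsatisfiable and that the conclusions of Lemma~\ref{lem:hash} hold. Fix a purchase $F$ of width at most $M^5/q$. Let $L_i(x)$ be the set of $y\in A$ such that, for some layer $j$ of round $i$, we have $(x,(y,z))\in F_j$ for more than half of all $z\in A$. Then
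\begin{equation}\label{eq:lists}
\sum_{x\in X}|L_i(x)|\le 2m\cdot\frac{M^5/q}{M^2/2}=\frac{4mM^3}{q}.
\end{equation}
Call $(x,x')$ \emph{supported} if there are choices $a_1,\dots,a_m$ whose partial sums satisfy $h_x(p_i)\in L_i(x)$ and $h_{x'}(p_i)\in L_i(x')$ for all $i$, and $h_x(p_m)=h_{x'}(p_m)=0$.

\begin{lemma}\label{lem:masks}
If $(x,x')$ is not supported, then $F$ passes with probability at most $mM^42^{-m}=o(1)$ over the masks.
\end{lemma}

\begin{proof}
A passing path must have, in some round $i$, a state $(y,y')$ with $y\notin L_i(x)$ or $y'\notin L_i(x')$. Fix such a round and state. In each of $m$ layers of the round, at most half of the masks put the representative of this state, with its address, in $F_j$. The masks are independent, so this happens in all $m$ layers with probability at most $2^{-m}$. Take a union bound over the $m$ rounds and $M^4$ states.
\end{proof}

\begin{lemma}\label{lem:prune}
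A random pair $(x,x')$ is supported with probability at most $1/50+o(1)$.
\end{lemma}

\begin{proof}
Let $\eta=28m^3/(qM)$ and $\mathcal H_0=\{0\}$. For $i=1,\dots,m$, let $\mathcal K_i$ be the set of all vectors $p+g_{i,a}$ with $p\in\mathcal H_{i-1}$, and let
\[
\mathcal H_i=\Bigl\{p\in\mathcal K_i:\ \Pr_x\bigl[x\text{ is good for }\mathcal K_i\text{ and }h_x(p)\in L_i(x)\bigr]\ge\eta\Bigr\}.
\]
These sets do not depend on the sampled pair $(x,x')$. A good $x$ has $h_x(p)\in L_i(x)$ for at most $m^2|L_i(x)|$ vectors $p\in\mathcal K_i$. By~\eqref{eq:lists} and $|X|\ge M^2$,
\[
|\mathcal H_i|\le\frac{4m^3M^3/q}{\eta|X|}\le\frac{M^2}{7}.
\]
Hence $|\mathcal K_i|\le M^2$ for every $i$. By Lemma~\ref{lem:hash}(a), except with probability $1/50$, both $x$ and $x'$ are good for every $\mathcal K_i$. Suppose that they are, and that $(x,x')$ is supported by $p_1,\dots,p_m$. There are two cases.

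\emph{Case 1: some $p_i$ lies outside $\mathcal H_i$.} For the first such $i$ we have $p_i\in\mathcal K_i\setminus\mathcal H_i$. For a fixed vector in this set, the event in the definition of $\mathcal H_i$ holds for both $x$ and $x'$ with probability less than $\eta^2$. So this case has probability at most $mM^2\eta^2=784m^7/q^2=o(1)$.

\emph{Case 2: $p_m\in\mathcal H_m$.} By~\eqref{eq:sum} we have $p_m\ne0$, yet both maps send it to zero. By Lemma~\ref{lem:hash}(b), this case has probability at most $|\mathcal H_m|(2/M^2)^2=o(1)$.
\end{proof}

The two lemmas prove part 2 of Theorem~\ref{thm:tests}.

\subsubsection{Completeness}

If $\varphi$ is satisfiable, fix $a_1,\dots,a_m$ with $p_m=0$. For each layer $j$ of round $i$, let
\[
F_j=\{(x,(h_x(p_i),z)):x\in X,\ z\in A\}.
\]
This purchase has width $|X||A|=m^4M^4$. It passes every test along the path given by $a_1,\dots,a_m$. This completes the proof of Theorem~\ref{thm:tests}.

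\section{Hardness for Distance Preservers and Directed Steiner Forest}\label{sec:connector}

We say that an edge set in a layered graph \emph{connects} a pair $(s,t)$ if it contains a monotone path from $s$ to $t$. The later sections use the formula $\varphi$ only through the next theorem.

\begin{theorem}\label{thm:connector}
A randomized polynomial-time algorithm turns $\varphi$ into a layered graph $N$, the \emph{connector}, with layers $0,\dots,D$, where $D=4m^2+1$. Its first layer $S$ (the sources) and last layer $T$ (the sinks) satisfy $M^6\le|S|=|T|\le q^{52}M^6$. The algorithm also outputs $P\subseteq S\times T$ with $|P|\ge M^{12}$, and the following hold.
\begin{enumerate}
\item $N$ has $\lesssim M^{11}$ vertices, and it connects every pair in $S\times T$.
\item If $\varphi$ is satisfiable, some set of $\lesssim M^{11}$ edges connects every pair in $S\times T$.
\item If $\varphi$ is unsatisfiable, then with high probability every edge set that connects at least half of $P$ has at least $M^{12}/q^3$ edges.
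\end{enumerate}
\end{theorem}

\subsection{Graphs with unique paths}

\begin{lemma}\label{lem:directions}
Let $M\le Z\le M^7$ and $1\le\Delta\le m^3$ be integers. We can construct an abelian group $\Gamma$ with $|\Gamma|\le q^{26}Z$ and a set $U\subseteq\Gamma$ of exactly $Z$ \emph{directions} with the following property. If $j\le\Delta$ and $u,u_1,\dots,u_j\in U$ satisfy $u_1+\dots+u_j=ju$, then $u_1=\dots=u_j=u$.
\end{lemma}

\begin{proof}
Let $b=\lceil Z^{1/d}\rceil$, so that $q\le b\le q^7$. The vectors in $[b]^{d+3}$ have at most $(d+3)b^2\le b^3$ different norms, so some $Z$ of them have the same norm. Take these as $U$, inside $\Gamma=\mathbb Z_{\Delta b}^{d+3}$. Then $|\Gamma|=\Delta^{d+3}b^db^3\le q^4\cdot qZ\cdot q^{21}$.

A sum of $j$ vectors of $U$, where $1\le j\le\Delta$, has entries in $[\Delta b]$. So the equation in the lemma also holds over the integers. It gives
$\sum_i\|u_i-u\|^2=2j\|u\|^2-2\langle ju,u\rangle=0$.
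\end{proof}

Let $\Delta\ge2$, and let $(\Gamma_1,U_1)$ and $(\Gamma_2,U_2)$ be given by the lemma. Their \emph{skeleton} has layers $0,\dots,\Delta$, each a copy of $\Gamma_1\times\Gamma_2$. An edge entering an odd layer adds any element of $U_1$ to the first coordinate. An edge entering an even layer adds any element of $U_2$ to the second. We call these \emph{odd} and \emph{even} edges.

A \emph{route} is a monotone path through all layers that uses one direction on all its odd edges and one on all its even edges. Let $\Lambda_i=\Gamma_i\times U_i$, and call its elements \emph{lines}. A route is specified by a pair $(\lambda,\pi)\in\Lambda_1\times\Lambda_2$, which gives the starting point and direction in each coordinate.

\begin{lemma}\label{lem:skeleton}
Every skeleton has these properties.
\begin{enumerate}
\item[(a)] A route is the only monotone path between its endpoints.
\item[(b)] All routes through an odd edge have the same $\lambda$. All routes through an even edge have the same $\pi$.
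\item[(c)] Every monotone path with two edges lies on exactly one route.
\end{enumerate}
\end{lemma}

\begin{proof}
For (a), apply Lemma~\ref{lem:directions} in each coordinate. For (b) and (c), note that a direction and a position in any one layer determine a unique line.
\end{proof}

\subsection{The Reduction}

Take the skeleton of depth $D=2J+1$ with $|U_1|=M^5$ and $|U_2|=M$. It has $\lesssim M^6$ vertices, $\lesssim M^{11}$ odd edges and $\lesssim M^7$ even edges. Let $S$ and $T$ be its first and last layers, and let $P$ be the set of endpoint pairs of routes. Then $|P|=|\Lambda_1||\Lambda_2|\ge M^{12}$.

Replace each skeleton vertex $v$ outside $S\cup T$ by the vertices $(v,\alpha,\sigma)$ with $\alpha\in X_0$ and $\sigma\in\Sigma$. This gives $\lesssim M^6\cdot M\cdot M^4=M^{11}$ vertices.

Construct the sampler of Theorem~\ref{thm:tests} once, and draw an independent test $\Pi_\lambda$ for each $\lambda\in\Lambda_1$. For each route $(\lambda,\pi)$, let $v_0,\dots,v_D$ be its vertices and let $x_j=(\alpha_j,\beta_j)$ be the addresses of $\Pi_\lambda$. Add the following edges, keeping a single copy of any edge added more than once.
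\begin{itemize}
\item For every $j\in[J]$ and $\sigma\in\Sigma$, add a \emph{toll edge} from $(v_{2j-1},\alpha_j,\sigma)$ to $(v_{2j},\beta_j,\sigma)$.
\item For every edge of $\Pi_\lambda$ from $\sigma$ in layer $j$ to $\sigma'$ in layer $j+1$, add a \emph{link edge} from $(v_{2j},\beta_j,\sigma)$ to $(v_{2j+1},\alpha_{j+1},\sigma')$. Edges at the start and end vertices of $\Pi_\lambda$ give link edges at $v_0$ and $v_D$ in the same way.
\end{itemize}
Link edges lie over odd skeleton edges, and toll edges lie over even ones. The vertices $v_{2j-1}$ and $v_{2j}$ have the same $\Gamma_1$-coordinate, which we denote by $z_j(\lambda)$. By Lemma~\ref{lem:skeleton}(b), a toll edge determines, and is determined by, its line $\pi$ together with its \emph{name} $(j,z_j(\lambda),x_j,\sigma)$.

Two additions take care of the remaining pairs. For each sink $t$, create a vertex $\hat t$ in layer 2 and a new monotone path from $\hat t$ to $t$.
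\begin{itemize}
\item \emph{The bypass.} Add the set $\Gamma_1\times\Gamma_2\times\{0,1\}$ to layer 1. Join each source $(s_1,s_2)$ to $(t_1,s_2,c)$ for every $t_1$, where $c=1$ exactly when $s_1,t_1$ are the two ends of a line in $\Lambda_1$. Join $(t_1,s_2,c)$ to $\hat t$ for every $t=(t_1,t_2)$, unless $c=1$ and $s_2,t_2$ are the two ends of a line in $\Lambda_2$. With the paths from the $\hat t$, this uses $\lesssim M^{11}$ edges and connects exactly the pairs outside $P$.
\item \emph{Direct edges.} For each sink $t$ add a vertex $\check t$ to layer 1, adjacent to $\hat t$. Join it to every source by a \emph{direct edge}. A direct edge helps to connect only one source--sink pair.
\end{itemize}
This completes $N$. Part 1 of Theorem~\ref{thm:connector} holds by construction.

\subsection{Analysis}

\subsubsection{Soundness}

Suppose that $\varphi$ is unsatisfiable and that the sampler satisfies part 2 of Theorem~\ref{thm:tests}. A set $B$ of names \emph{serves} a line $\lambda\in\Lambda_1$ if $\Pi_\lambda$ is passed by the purchase
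\[
F_j^\lambda=\{(x,\sigma):(j,z_j(\lambda),x,\sigma)\in B\}.
\]

\begin{lemma}\label{lem:sample}
With high probability, every set $B\subseteq[J]\times\Gamma_1\times X\times\Sigma$ with $|B|\le|\Lambda_1|/q^2$ serves at most $0.3|\Lambda_1|$ lines.
\end{lemma}

\begin{proof}
Fix $B$. Call $(j,z)$ \emph{crowded} if more than $M^5/q$ names in $B$ begin with $(j,z)$. There are at most $q|B|/M^5$ crowded pairs, and for each one exactly $M^5$ lines have $z_j(\lambda)=z$. So at most $q|B|\le|\Lambda_1|/20$ lines meet a crowded pair.

For every other line, $F^\lambda$ has width at most $M^5/q$ and does not depend on the sampled tests. These lines are therefore served independently, each with probability at most $1/5$. By Hoeffding's inequality, more than $|\Lambda_1|/4$ of them are served with probability at most $\exp(-|\Lambda_1|/200)$.

There are $q^{O(d)}$ possible names, so there are only $\exp(O(d\log q)\,|\Lambda_1|/q^2)$ choices of $B$. A union bound finishes the proof.
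\end{proof}

Assume the conclusion of the lemma, and let $H$ connect at least half of $P$. If $H$ has at least $|P|/10$ direct edges, we are done. Otherwise it connects at least $0.4|P|$ pairs of $P$ by link and toll edges, since the bypass connects none of them.

Consider such a path for the route $(\lambda,\pi)$. By Lemma~\ref{lem:skeleton}(a) it lies over that route. By Lemma~\ref{lem:skeleton}(b), all its link edges come from $\Pi_\lambda$. Toll edges preserve $\sigma$, so the path traces a path from start to end in $\Pi_\lambda$. Hence $\lambda$ is served by the set $B_\pi$ of names of the toll edges of $H$ with line $\pi$.

Let $f$ be the fraction of $\pi\in\Lambda_2$ with $|B_\pi|>|\Lambda_1|/q^2$. Then $f+0.3(1-f)\ge0.4$, so $f\ge1/7$. Toll edges with different lines are distinct, and therefore
\[
|H|\ge\sum_\pi|B_\pi|\ge\frac{|P|}{7q^2}\ge\frac{M^{12}}{q^3}.
\]
This proves part 3 of Theorem~\ref{thm:connector}.

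\subsubsection{Completeness}

Suppose that $\varphi$ is satisfiable, and let $F$ be the purchase from Theorem~\ref{thm:tests}. For each $\lambda$ fix one path along which $F$ passes $\Pi_\lambda$. Take its image over every route $(\lambda,\pi)$. These paths connect all of $P$.

They use one link edge over each odd skeleton edge, because that edge determines $\lambda$. They use at most $|F_j|\le m^4M^4$ toll edges over each even skeleton edge. The total is $\lesssim M^{11}+M^7\cdot M^4$. Adding the bypass connects the remaining pairs, which proves part 2 of Theorem~\ref{thm:connector}.

\subsubsection{Putting it Together}

\begin{proof}[Proof of Theorem~\ref{thm:pairs}]
Use the graph $N$ with demands $P$. Every demand is at distance $D$, so its shortest paths are exactly its monotone paths. They are also its directed paths when all edges are oriented forwards. For pairwise spanners, set every distance bound to $D$. The gap between the two cases of Theorem~\ref{thm:connector} is $q^{d-O(1)}$, while $n\le q^{11d+O(1)}$. The gap exceeds $n^{1/11-\eps}$ when $d$ is large enough.
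\end{proof}

\section{Hardness for Additive Spanners}\label{sec:additive}

\subsection{The Reduction}

Let $N,S,T,P$ be given by Theorem~\ref{thm:connector}, and let $\ell=m+1$. Take a new skeleton $K$ of depth $16m$, using in both coordinates the same group and the same set $U$ of $|S|$ directions. Lemma~\ref{lem:directions} applies because $|S|\le M^7$. Each layer of $K$ has at least $M^{12}$ vertices, and $K$ has $\lesssim M^{12}$ vertices in all. Identify $U$ with $S$ and also with $T$.

We build an unweighted graph $G$ in three steps, giving each vertex a \emph{height} $\hgt(\cdot)$.

\paragraph{Junctions and wires.}
For a vertex $v$ in layer $j$ of $K$, let $t_v=j(D+3+2\ell)$. The \emph{junction} of $v$ consists of:
\begin{itemize}
\item a copy of $N$, with layer $i$ at height $t_v+1+i$;
\item for each source, an \emph{in-port} at height $t_v$ adjacent to it;
\item for each sink, an \emph{out-port} at height $t_v+D+2$ adjacent to it;
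\item two paths, the \emph{entry track} and the \emph{exit track}, each with one vertex at each of the heights $t_v,\dots,t_v+D+2$.
\end{itemize}
For an edge of $K$ from $v$ to $v'$ with direction $u$, add a \emph{wire}: a path with one vertex at each of the $2\ell$ heights between the two junctions. Join its lowest vertex to the out-port of sink $u$ at $v$, and to the top of the exit track of $v$. Join its highest vertex to the in-port of source $u$ at $v'$, and to the bottom of the entry track of $v'$. Call the resulting graph $G_0$.

\paragraph{A shifted copy.}
Let $G_1$ be a copy of $G_0$ with all heights raised by $1/2$. From now on the junction of $v$ means the union of its two copies. A \emph{connector vertex} is a vertex of any copy of $N$. Join each connector vertex by a \emph{slow edge} to every track vertex of its junction whose height differs from its own by at most $1/2$. There are six such track vertices.

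\paragraph{The shadow.}
For each vertex $v$ of $K$ add a \emph{trunk}, which is a path with one vertex at each of the heights $t_v-\ell,\dots,t_v+D+2+\ell$. For each edge of $K$ from $v$ to $v'$, join the top of the trunk of $v$ to the bottom of the trunk of $v'$. Call this graph the \emph{shadow} $R$.

Each vertex $w$ of $G_0\cup G_1$ belongs to one vertex $v$ of $K$: either it lies in the junction of $v$, or it lies in the half of a wire nearest that junction. Let $\psi(w)$ be the vertex of the trunk of $v$ at height $\lfloor\hgt(w)\rfloor$. Join each connector vertex $w$ to $\psi(w)$ by a new path of length $\ell$, called a \emph{spoke}. Give its inner vertices the height of $\psi(w)$.

\medskip
This completes $G$, which has $\lesssim M^{12}\cdot M^{11}=M^{23}$ vertices. The heights of adjacent vertices differ by at most $1$. Extend $\psi$ to all of $G$ by fixing $R$ and collapsing each spoke to its end in $R$. Then $\psi$ sends every edge of $G$ to an edge or a single vertex of $R$.

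\subsection{Analysis}

\subsubsection{Soundness}

Call a route of $K$ \emph{hard} if its odd direction $s$ and even direction $t$ satisfy $(s,t)\in P$. Such a route visits $8m$ junctions in odd layers. At each of them, its incoming wire leads to source $s$ and its outgoing wire leaves from sink $t$.

\begin{lemma}\label{lem:loss}
Let $H$ be a $+m$-spanner of $G$, and consider a hard route with directions $(s,t)$. In at least $6m$ of its junctions in odd layers, $H$ connects $(s,t)$ within one of the two copies of $N$.
\end{lemma}

\begin{proof}
Let $w$ be the out-port in $G_0$ by which the route leaves its first junction. Let $w'$ be the in-port in $G_0$ by which it enters its last. Since $N$ connects every source to every sink, $d_G(w,w')=\hgt(w')-\hgt(w)$.

Let $\rho$ be a shortest path from $w$ to $w'$ in $H$. Define the \emph{loss} of an edge of $\rho$ to be $1$ minus the height it gains. Losses are nonnegative multiples of $1/2$, and they sum to at most $m$. A spoke loses at least $\ell-1/2>m$, and descending a wire loses more. So $\rho$ avoids the shadow and only climbs wires. By Lemma~\ref{lem:skeleton}(a), it visits exactly the junctions of the route.

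Consider the part of $\rho$ between two consecutive wires. At most $2m$ such parts have positive loss. A part with zero loss gains height $1$ on every edge, so it uses no slow edge. It cannot use the entry track, whose top is not adjacent to a wire. It cannot use the exit track, whose bottom is not adjacent to a wire. Hence it passes through the in-port, along a monotone path in a copy of $N$, and through the out-port.
\end{proof}

\begin{theorem}\label{thm:add-sound}
If $N$ satisfies part 3 of Theorem~\ref{thm:connector}, then every $+m$-spanner $H$ of $G$ has at least $M^{24}/q^3$ edges.
\end{theorem}

\begin{proof}
For a vertex $v$ in an odd layer of $K$, let $H_v$ be the set of edges of $N$ that have at least one of their two copies at $v$ in $H$. By Lemma~\ref{lem:skeleton}(c), for each pair in $P$ exactly one route with those directions passes through $v$. So by Lemma~\ref{lem:loss}, the average over such $v$ of the fraction of $P$ connected by $H_v$ is at least $3/4$.

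It follows that $H_v$ connects at least half of $P$ for at least half of these vertices, and hence for at least $M^{12}$ of them. Each contributes at least $M^{12}/q^3$ edges to $H$, and different junctions are disjoint.
\end{proof}

\subsubsection{Completeness}

Suppose that $\varphi$ is satisfiable. In every copy of $N$, keep the edges given by part 2 of Theorem~\ref{thm:connector}. Also keep all edges of $G$ outside the copies of $N$, of which there are $O(|V(G)|)$. The resulting subgraph $H$ has $\lesssim M^{23}$ edges.

\begin{theorem}\label{thm:add-complete}
$H$ is a $+1$-spanner of $G$.
\end{theorem}

\begin{proof}
Let $\rho$ be a shortest path in $G$. Every edge missing from $H$ joins two connector vertices. We may therefore trim $\rho$ and assume that its ends $w\ne w'$ are connector vertices. There are three cases.

\emph{Case 1: $\rho$ uses a spoke.} Then it traverses at least two whole spokes, and $\psi$ collapses both. Hence
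\begin{equation}\label{eq:shadow}
d_R(\psi(w),\psi(w'))\le|\rho|-2\ell .
\end{equation}
The shadow and the spokes of $w$ and $w'$ lie in $H$, so $d_H(w,w')\le|\rho|$.

\emph{Case 2: $\rho$ uses no spoke, but it both climbs and descends wires.} Then it enters some junction and next leaves it by a wire on the same side. On each of these two wires, the vertex $\ell$ steps from the junction is sent by $\psi$ to the same end of the trunk. The part of $\rho$ between these two vertices has length at least $2\ell$, and its image is a closed walk. Removing that walk from the image of $\rho$ gives~\eqref{eq:shadow} again.

\emph{Case 3: $\rho$ uses no spoke, and it traverses all its wires, if any, in the same direction.} By symmetry assume $\hgt(w)\le\hgt(w')$. Let $z$ be the vertex at height $\hgt(w)+1/2$ on an exit track in the junction of $w$. A slow edge joins $w$ to $z$. If $\hgt(w)=\hgt(w')$, then $\rho$ uses no wire, so $w'$ is also adjacent to $z$. In that case $d_H(w,w')\le2\le|\rho|+1$.

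Otherwise we climb from $z$, staying in whichever of $G_0,G_1$ contains it. If $\rho$ uses no wire, we stay on the exit track. If it does, we climb to the top of the exit track and follow the wires of the same edges of $K$ as $\rho$. We cross each intermediate junction through its copy of $N$, in which $H$ connects every source to every sink. At the junction of $w'$ we take the entry track.

In either event, each edge of the climb gains height $1$. We stop at the track vertex of height $\hgt(w')-1/2$ or $\hgt(w')$, and take the slow edge to $w'$. Therefore
\[
d_H(w,w')\le 2+\bigl(\hgt(w')-\hgt(w)-\tfrac12\bigr)\le|\rho|+\tfrac32 .
\]
Distances are integers, so $d_H(w,w')\le|\rho|+1$.
\end{proof}

\subsubsection{Putting it Together}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Choose an absolute integer constant $C$ such that $n=q^CM^{23}$ bounds both $|V(G)|$ and the size of the spanner in Theorem~\ref{thm:add-complete}. Attach leaves to $G$ until it has exactly $n$ vertices. Each leaf raises the optimum by exactly one, for every additive stretch.

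If $\varphi$ is satisfiable, there is now a $+1$-spanner with at most $2n$ edges. If not, then with high probability every $+m$-spanner has at least
\[
M^{24}/q^3=n^{(24d-3)/(23d+C)}
\]
edges, by Theorem~\ref{thm:add-sound}. This exceeds $2n^{24/23-\eps}$ when $d$ is large enough. Finally, $q\le m^{2d}$ gives $m\ge n^\delta$ for $\delta=1/(2d(23d+C))$.
\end{proof}

\section{Hardness for Multiplicative Spanners}\label{sec:mult}

\subsection{The Reduction}

Fix $k\ge2$. Let $N,S,T,P$ be given by Theorem~\ref{thm:connector}, and let $Q=|S|$. Choose an absolute integer constant $C$ such that $q^CM^{11}$ bounds the quantities in parts 1 and 2 of that theorem. Let $n_0$ be the least integer with
\begin{equation}\label{eq:n0}
n_0\ge q^CM^{11}\qquad\text{and}\qquad\gamma_k(n_0)\ge2000Q^2 .
\end{equation}
Since $\gamma_k(n)\ge n-1$, the number $n_0$ is polynomial in $m$. The reduction takes as advice a graph with $n_0$ vertices, at least $2000Q^2$ edges, and girth greater than $k+1$. This advice depends only on $m$.

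Pass to a bipartite subgraph with exactly $1000Q^2$ edges. Split its vertices of large degree until all degrees are at most $Q$. This adds at most $2000Q\le n_0$ vertices and does not decrease the girth. Call the result $W$.

Choose $f(v)\in S$ for each left vertex $v$ of $W$, and $f(v)\in T$ for each right vertex, uniformly and independently. The graph $G$ consists of:
\begin{itemize}
\item the graph $W$, with edges of length $4D$;
\item the graph $N$, with edges of length $2$;
\item for each vertex $v$ of $W$, an \emph{attachment edge} from $v$ to $f(v)$ of length $(2k-1)D$;
\item for each $i\in[D]$, a \emph{hub} joined by edges of length $2$ to all vertices in layers $i-1$ and $i$ of $N$.
\end{itemize}
The graph is connected and has at most $4n_0$ vertices. Attach leaves until it has exactly $n=4n_0$.

\subsection{Analysis}

\subsubsection{Soundness}

Call $(s,t)$ \emph{covered} if some edge $uv$ of $W$ has $f(u)=s$ and $f(v)=t$.

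\begin{lemma}\label{lem:cover}
With probability at least $0.98$, at least three quarters of $P$ is covered.
\end{lemma}

\begin{proof}
The number of edges sent to a fixed pair has mean $1000$. Disjoint edges are sent there independently. There are at most $2000Q^3$ ordered pairs of distinct edges that share an end, and both edges of such a pair are sent there with probability $Q^{-3}$. So the variance is at most $3000$. By Chebyshev's inequality, the pair is uncovered with probability at most $0.003$. Now apply Markov's inequality to the number of uncovered pairs in $P$.
\end{proof}

\begin{lemma}\label{lem:canonical}
If a $k$-spanner $H$ of $G$ omits an edge $uv$ of $W$, where $u$ is on the left, then $H$ connects $(f(u),f(v))$ in $N$.
\end{lemma}

\begin{proof}
$H$ contains a path from $u$ to $v$ of length at most $4kD$. If this path stayed in $W$, it would form with $uv$ a cycle of at most $k+1$ edges. So it uses a positive even number of attachment edges. Four of them have total length $4(2k-1)D>4kD$, so it uses exactly two.

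The rest of the path has length at most $2D$, and so contains no edge of $W$. It therefore runs from $f(u)$ to $f(v)$ with at most $D$ edges. Passing through a hub takes two edges and advances at most one layer. Hence this part is a monotone path in $N$.
\end{proof}

Suppose that $\varphi$ is unsatisfiable. With probability greater than $1/2$, the conclusions of Lemma~\ref{lem:cover} and of part 3 of Theorem~\ref{thm:connector} both hold. Choose one edge of $W$ for each covered pair of $P$. A $k$-spanner either keeps at least $|P|/4$ of these edges or, by Lemma~\ref{lem:canonical}, connects at least half of $P$. In both cases it has at least $M^{12}/q^3$ edges.

\subsubsection{Completeness}

Suppose that $\varphi$ is satisfiable. Keep the attachment edges, the hub edges, the leaf edges, and the edges of $N$ given by part 2 of Theorem~\ref{thm:connector}. These are at most $2n_0+2n_0+4n_0+n_0\le3n$ edges.

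An omitted edge of $N$ has a detour of length $4\le2k$ through a hub. An edge $uv$ of $W$ has a detour through $f(u)$ and $f(v)$ of length $2(2k-1)D+2D=4kD$. Every edge is thus stretched by a factor of at most $k$, so the subgraph is a $k$-spanner.

\subsubsection{Putting it Together}

\begin{proof}[Proof of Theorem~\ref{thm:mult}]
The gap between the two cases is at least $M^{12}/(3q^3n)$. By the minimality of $n_0$ in~\eqref{eq:n0}, either $n_0=q^CM^{11}$ or $\gamma_k(n_0-1)<2000Q^2$. In the first case $n^{12/11}\lesssim M^{12}$. In the second, averaging over induced subgraphs on $n_0-1$ vertices gives $\gamma_k(n)=O(\gamma_k(n_0-1))\lesssim M^{12}$. So the gap is at least
\[
q^{-O(1)}\min\{\gamma_k(n)/n,\ n^{1/11}\}.
\]
Since $n\ge q^{11d}$, the factor $q^{-O(1)}$ exceeds $n^{-\eps}$ when $d$ is large enough. An algorithm with the stated ratio would therefore decide 3SAT in randomized polynomial time with one-sided error and polynomial advice. Amplifying and fixing the random bits gives $\mathrm{NP}\subseteq\mathrm{P/poly}$.
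\end{proof}

\end{document}
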